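\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\newcommand{\gus}{G^{(0)}}
\newcommand{\gudu}{G^u_u}
\newcommand{\CC}{\mathscr{C}}

\title{GROUPOIDS WHOSE REDUCED $C^*$-ALGEBRAS ARE GCR}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a locally compact groupoid with a Haar system. We show that the reduced $C^*$-algebra of $G$ is GCR if and only if the full $C^*$-algebra is, and we characterize this property in terms of the orbits and the stabilizers. In particular, if $C^*_r(G)$ is GCR then every orbit is locally closed. We prove the corresponding results for CCR algebras. No amenability is assumed, and $G$ need not be Hausdorff or second countable. As a special case, a locally compact group is type I as soon as its reduced $C^*$-algebra is.
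\end{abstract}

\maketitle

\section{INTRODUCTION}

A $C^*$-algebra is GCR, or type I, if the image of each irreducible representation contains the compact operators. It is CCR if each such image equals the compact operators. A locally compact group is called GCR or CCR when its full $C^*$-algebra is. For groupoids the basic result is the following.

\begin{thm*}[Clark \cite{Cla07}, van Wyk \cite{vW18}]
For a second countable locally compact Hausdorff groupoid $G$ with a Haar system, $C^*(G)$ is GCR precisely when $\gus/G$ is $T_0$ and every stabilizer is GCR.
\end{thm*}

Gootman proved this for transformation groups \cite{Goo73}. Clark proved it for groupoids with amenable stabilizers, and van Wyk removed that hypothesis by showing that $\gus/G$ is $T_0$ whenever $C^*(G)$ is GCR. There is a parallel theorem for CCR algebras, in which the orbits are required to be closed \cite{Cla07,vW19}.

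The reduced algebra $C^*_r(G)$ is a quotient of $C^*(G)$, so it is formally weaker to assume that $C_r^*(G)$ is GCR. Van Wyk and Williams recently obtained the corresponding criteria for $C^*_r(G)$, again for second countable Hausdorff groupoids with amenable stabilizers \cite[Proposition 4.2]{vWW}. There are two obstacles to going further. The proofs in \cite{Cla07,vW18} detect an orbit by inducing the trivial representation of its stabilizer, and the result need not factor through $C^*_r(G)$. Moreover, $C^*_r(G)$ may see only the reduced dual of a stabilizer. We overcome both obstacles, and we also drop the separation and countability hypotheses.

\begin{thm*}
Let $G$ be a locally compact groupoid with Hausdorff unit space and a Haar system. The following are equivalent:
\begin{enumerate}
\item[(a)] $C^*_r(G)$ is GCR;
\item[(b)] $C^*(G)$ is GCR;
\item[(c)] $G$ is regular and every stabilizer is GCR.
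\end{enumerate}
The same holds with CCR in place of GCR, provided that in \textup{(c)} the orbits are also required to be closed.
\end{thm*}

Regularity is a topological condition (Definition \ref{regular}). It always implies that the orbits are locally closed, and for second countable $G$ it is equivalent to $\gus/G$ being $T_0$. We do not know of an earlier proof of (a)$\Rightarrow$(b) even when $G$ is a group.

We use no direct integrals or ergodic measures. To control the orbits, we pass to a minimal quotient of $C^*_r(G)$ that retains the norms of non-negative functions. A compact operator in this quotient shows that finitely many compact pieces of orbits cover an open set. To control a stabilizer $H$, we use that on $C_c(H)$ the ratio of the full norm to the reduced norm grows at most exponentially with the support. A GCR algebra satisfies certain polynomial identities up to an error that decays fast enough to beat this growth. The identities then hold exactly in a given irreducible representation of $H$, where they produce an operator of finite rank. The use of exact polynomial identities to carry dimension bounds from one family of representations to another goes back to Godement \cite{God52}.

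Section \ref{orbits} treats the orbits, and Section \ref{groups} treats groups. Section \ref{induced} sets up induction in the generality we need. The theorem above is Theorem \ref{mainthm}.

\section{PRELIMINARIES}

Throughout, $G$ is a topological groupoid in which every point has a compact Hausdorff neighbourhood, and $\gus$ is locally compact Hausdorff. The fibres $G^u=r^{-1}(u)$ and $G_u=s^{-1}(u)$ are then closed and Hausdorff. The stabilizer of $u$ is $\gudu=G^u\cap G_u$, and its orbit is $[u]=r(G_u)$. For the basic theory in this setting see \cite{KS02,Tu04}.

Let $\CC(G)$ be the span of the spaces $C_c(V)$, where $V\subset G$ is open and Hausdorff and functions are extended by zero. If $G$ is Hausdorff, this is $C_c(G)$. Let $\CC^+$ be the set of pointwise non-negative members of $\CC(G)$. For each compact set, some member of $\CC^+$ is at least $1$ on that set. If $Y\subset G$ is closed and Hausdorff, then restriction maps $\CC(G)$ onto $C_c(Y)$, by partitions of unity and Tietze's theorem.

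We fix a Haar system $\{\lambda^u\}$, and write $\lambda_u$ for the image of $\lambda^u$ under inversion. Its existence makes $r$ and $s$ open. The space $\CC(G)$ is a normed $*$-algebra with
\begin{gather*}
f*g(x)=\int f(y)g(y^{-1}x)\,d\lambda^{r(x)}(y),\qquad f^*(x)=\overline{f(x^{-1})},\\
\|f\|_I=\sup_u\max\Big\{\int|f|\,d\lambda^u,\int|f|\,d\lambda_u\Big\}.
\end{gather*}
Powers and polynomials of functions always refer to convolution. The algebra $C^*(G)$ is the completion for the supremum over all $I$-norm decreasing $*$-representations. A non-degenerate representation $\pi$ of $C^*(G)$ determines a representation $M$ of $C_0(\gus)$ by $M(b)\pi(f)=\pi(bf)$, where $bf=(b\circ r)f$. Similarly we write $fb=f(b\circ s)$.

The regular representation $L^u$ acts on $L^2(G_u,\lambda_u)$ by
\begin{equation}\label{kernel}
L^u(f)\xi(x)=\int f(xy^{-1})\xi(y)\,d\lambda_u(y).
\end{equation}
Its equivalence class depends only on $[u]$, and $C^*_r(G)$ is the completion for the norm $\sup_u\|L^u(f)\|$. Writing $g_u=g|_{G_u}$, we have
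\[
(L^u(f)g_u\mid g_u)=(g^**f*g)(u),\qquad \|g_u\|^2=(g^**g)(u).
\]

The next lemma is immediate when $G$ is Hausdorff. The limit formula in its proof is a standard device for non-Hausdorff groupoids; compare \cite{KS02,Tu04}.

\begin{lem}\label{semicont}
Every $f\in\CC^+$ is lower semicontinuous. For every $f\in\CC(G)$, the function $u\mapsto\int|f|\,d\lambda^u$ is upper semicontinuous.
\end{lem}

\begin{proof}
If $(x_i)$ is a universal net in $G$ and $Y$ is its set of limits, then $f(x_i)\to\sum_{y\in Y}f(y)$. This is clear for $f\in C_c(V)$, because $Y\cap V$ has at most one point, and it follows in general by linearity. The first assertion follows.

Fix $u$. Using a partition of unity on $G^u$, choose finitely many $f_j\in C_c(V_j)$ such that $\sum f_j=f$ and $\sum|f_j|=|f|$ on $G^u$. Then $f'=f-\sum f_j$ vanishes on $G^u$, so the limit formula gives $\sup_{G^v}|f'|\to0$ as $v\to u$. Since $f'$ vanishes off a compact set, $\int|f'|\,d\lambda^v\to0$. Hence
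\[
\limsup_{v\to u}\int|f|\,d\lambda^v\le\sum_j\int|f_j|\,d\lambda^u=\int|f|\,d\lambda^u.\qedhere
\]
\end{proof}

A non-empty closed invariant set $F\subset\gus$ is \emph{irreducible} if any two non-empty relatively open invariant subsets of $F$ meet. Closures of invariant sets are invariant, so this says that each such subset is dense in $F$. Orbit closures are irreducible.

\begin{dfn}\label{regular}
We call $G$ \emph{regular} if every irreducible set $F$ contains a unit $u$ for which $r:G_u\to F$ is an open map.
\end{dfn}

Suppose that $G$ is regular and $u\in\gus$. An orbit that is open in $\overline{[u]}$ must equal $[u]$. So $r:G_u\to\overline{[u]}$ is open for every $u$. In particular, orbits are locally closed and $\gus/G$ is $T_0$.

Ideals of $C^*$-algebras are closed and two-sided. We write $\|T\|_e$ for the distance from an operator $T$ to the compact operators. For $T\ge0$, we write $\rk_tT$ for the rank of the spectral projection $1_{(t,\infty)}(T)$.

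\begin{lem}\label{gcr}
A non-zero GCR algebra $B$ has a non-zero ideal $J$ with Hausdorff spectrum such that
\[
\sup_{\rho\in\widehat B}\rk_t\rho(h)<\infty\qquad\text{whenever $h\in B$ is positive and $t>\|h+J\|$.}
\]
If $B$ is prime, then it has a faithful irreducible representation.
\end{lem}

\begin{proof}
There is a non-zero positive $e\in B$ whose image in each irreducible representation has rank at most one. See \cite[\S\S6.1--6.2]{Ped79}, and \cite{Sak67} for the fact that separability is not needed. Let $J$ be the ideal generated by $e$. It is Morita equivalent to the commutative algebra $\overline{eBe}$, so $\widehat J$ is Hausdorff. Given $h$ and $t$, there is $y=\sum_{i=1}^da_ieb_i$ with $\|h-y\|<t$. Each $\rho(y)$ has rank at most $d$, so $\rk_t\rho(h)\le d$. If $B$ is prime, then $\widehat J$ is a single point. The corresponding representation of $B$ is faithful on $J$, and hence on $B$.
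\end{proof}

\section{NON-NEGATIVE FUNCTIONS AND ORBITS}\label{orbits}

The aim of this section is the following strengthening of the main theorem of \cite{vW18}.

\begin{thm}\label{orbitthm}
If $C^*_r(G)$ is GCR, then $G$ is regular. If $C^*_r(G)$ is CCR, then in addition all orbits are closed.
\end{thm}

\begin{lem}\label{powers}
Let $f\in\CC^+$, $h=f^**f$ and $0<t<\|L^u(h)\|$. There is $g\in\CC^+$ with $\sup_v\|g_v\|\le1$ such that, for all large $n$, the set
\[
\Omega_n=\{v\in\gus:(L^v(h^n)g_v\mid g_v)>t^n\}
\]
is an open neighbourhood of $u$. In particular, $\{v:\|L^v(h)\|>t\}$ is open.
\end{lem}

\begin{proof}
Take $t<t'<\|L^u(h)\|$. Choose $\xi\in C_c(G_u)$ that is not annihilated by $1_{(t',\infty)}(L^u(h))$. Then $(L^u(h^n)\xi\mid\xi)\ge c(t')^n$ for some $c>0$ and all $n$. Choose $g\in\CC^+$ with $g_u\ge|\xi|$. The kernel of $L^u(h^n)$ in \eqref{kernel} is non-negative, so the same bound holds for $g_u$. Since $g^**g$ is bounded, we may rescale so that $\sup_v\|g_v\|\le1$, changing only $c$. Thus $u\in\Omega_n$ for large $n$. The set $\Omega_n$ is open because $g^**h^n*g$ is lower semicontinuous. On $\Omega_n$ we have $\|L^v(h)\|>t$.
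\end{proof}

The next representation takes over the role played in \cite{Cla07,vW18} by the representations induced from trivial ones.

\begin{prop}\label{norming}
Suppose that $C^*_r(G)$ is GCR and $F$ is irreducible. There is an irreducible representation $\pi$ of $C^*_r(G)$ such that
\begin{equation}\label{normeq}
\|\pi(f)\|=\sup_{v\in F}\|L^v(f)\|\qquad\text{for all }f\in\CC^+,
\end{equation}
and such that $\|\pi(f)\|_e<\|\pi(f)\|$ for some $f\in\CC^+$.
\end{prop}

\begin{proof}
Let $A$ be the quotient of $C^*_r(G)$ with norm $\|a\|_A=\sup_{v\in F}\|L^v(a)\|$. Consider the ideals $I$ of $A$ such that $\|f+I\|=\|f\|_A$ for all $f\in\CC^+$. The norm modulo the closed union of a chain of ideals is the infimum of the quotient norms. So Zorn's lemma gives a maximal such ideal $I$. It is proper.

We claim that $I$ is prime. Otherwise $I=I_1\cap I_2$ with both $I_i$ strictly larger than $I$. By maximality there are $f_i\in\CC^+$ with $\|f_i+I_i\|<\|f_i\|_A=1$. Put $h_i=f_i^**f_i$, and choose $\theta,t\in(0,1)$ with $\|h_i+I_i\|\le\theta<t^2$ for $i=1,2$. The two sets $\{v\in F:\|L^v(h_i)\|>t\}$ are non-empty, relatively open and invariant, so they have a common point $u$. Let $g_1,g_2$ be given by Lemma \ref{powers} for $h_1,h_2$ at $u$, and put $\xi_i=(g_i)_u$. Choose $k\in\CC^+$ with $k(xy^{-1})\ge\xi_1(x)\xi_2(y)$ for all $x,y\in G_u$.

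The function $a_n=h_1^n*k*h_2^n$ lies in $\CC^+$. By \eqref{kernel}, for large $n$,
\[
(L^u(a_n)\xi_2\mid\xi_1)\ge(L^u(h_1^n)\xi_1\mid\xi_1)\,(L^u(h_2^n)\xi_2\mid\xi_2)>t^{2n}.
\]
Therefore
\[
t^{2n}<\|a_n\|_A=\|a_n+I\|=\max_i\|a_n+I_i\|\le\theta^n\|k\|_A,
\]
which is false for large $n$. This proves the claim.

By Lemma \ref{gcr}, $I$ is the kernel of an irreducible representation $\pi$ of $A$, and \eqref{normeq} holds. The preimage of the compact operators is an ideal strictly larger than $I$. So the last assertion follows from the maximality of $I$.
\end{proof}

By a \emph{compact piece} of $F$ we mean a set $r(K)$, where $K\subset G_v$ is compact and $v\in F$. Such a set is closed and lies in one orbit.

\begin{prop}\label{cover}
Let $\pi$ satisfy \eqref{normeq}. Suppose that $u\in F$, $f\in\CC^+$ and $\|\pi(f)\|_e<\|L^u(f)\|$. Then finitely many compact pieces cover a neighbourhood of $u$ in $F$.
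\end{prop}

\begin{proof}
Put $h=f^**f$ and take $\|\pi(h)\|_e<t<\|L^u(h)\|$. Fix $g$ and $n$ as in Lemma \ref{powers}, and let $\Omega=\Omega_n\cap F$. Write $\pi(h^n)=T+E$, where $T$ has finite rank and $\delta:=t^n-\|E\|>0$. Let $K$ be a compact set off which $g$ vanishes, and put $C_v=r(K\cap G_v)$ for $v\in\Omega$. These compact sets are non-empty.

If $b\in C_c(\gus)$ takes values in $[0,1]$ and equals $1$ on $C_v$, then $bh^n\in\CC^+$, and
\[
\|M(b)\pi(h^n)\|\ge\|L^v(bh^n)\|\ge(L^v(h^n)g_v\mid g_v)>t^n.
\]
Hence $\|M(b)T\|\ge\delta$. If $C_{v_1},\dots,C_{v_m}$ are pairwise disjoint, we can choose such functions $b_1,\dots,b_m$ with disjoint supports. In terms of the Hilbert--Schmidt norm,
\[
m\delta^2\le\sum_j\|M(b_j)T\|_2^2\le\|T\|_2^2.
\]
So there is a disjoint family $C_{v_1},\dots,C_{v_m}$ of maximal size. For $v\in\Omega$, the set $C_v$ meets some $C_{v_j}$. That is, there are $x\in K\cap G_v$ and $y\in K\cap G_{v_j}$ with $r(x)=r(y)$. Then $v=r(x^{-1}y)$. Thus the compact pieces $r(K^{-1}K\cap G_{v_j})$ cover $\Omega$.
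\end{proof}

The last ingredient is the usual open mapping argument; compare \cite{Ram90}.

\begin{lem}\label{open}
Let $F$ be closed and invariant, $u\in F$, and $K\subset G_u$ compact. If $r(K)$ has non-empty interior in $F$, then $r:G_u\to F$ is open.
\end{lem}

\begin{proof}
There is $y\in K$ such that every neighbourhood of $y$ in $G_u$ has an image with non-empty interior in $F$. Otherwise finitely many closed nowhere dense sets would cover $r(K)$.

Let $V$ be a neighbourhood of a point $x$ in $G_u$. Choose open neighbourhoods $V_1$ of $xy^{-1}$ in $G$ and $V_2$ of $y$ in $G_u$ with $V_1V_2\subset V$ and $xV_2^{-1}\subset V_1$. Let $U\subset r(V_2)$ be non-empty and open in $F$. Then $r(V_1\cap s^{-1}(U))$ is open in $F$ and is contained in $r(V)$. It contains $r(x)=r(xz^{-1})$, where $z\in V_2$ is any point with $r(z)\in U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orbitthm}]
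Let $F$ be irreducible, and take $\pi$ and $f$ from Proposition \ref{norming}. By \eqref{normeq}, Proposition \ref{cover} applies at some point of $F$. So some compact piece has non-empty interior in $F$, and $G$ is regular by Lemma \ref{open}.

Now let $C_r^*(G)$ be CCR and $F=\overline{[u]}$. Then $\|\pi(f)\|_e=0$ for all $f$, so Proposition \ref{cover} applies at every $v\in F$. Let $\Omega$ be the resulting open neighbourhood of $v$ in $F$. Then $\Omega\cap[u]$ is contained in a compact subset of $[u]$, and $v$ lies in its closure. Hence $v\in[u]$.
\end{proof}

\section{FULL AND REDUCED GROUP $C^*$-ALGEBRAS}\label{groups}

In this section $H$ is an arbitrary locally compact group, and $C_c(H)$ has its usual $*$-algebra structure. We prove:

\begin{thm}\label{groupthm}
If $C^*_r(H)$ is GCR, then so is $C^*(H)$. If $C^*_r(H)$ is CCR, then so is $C^*(H)$.
\end{thm}

Write $|\cdot|$ for left Haar measure, and fix a compact symmetric neighbourhood $V$ of the identity. For non-empty compact $K\subset H$ and non-zero $f\in C_c(H)$, put
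\[
w(K)=\frac{|VKV|\,|VK^{-1}V|}{|V|^2},\qquad w(f)=w(\supp f).
\]
Then $w$ is increasing in $K$, and $w(K^{-1})=w(K)\ge1$. We set $w(0)=1$. The following estimates are of a classical kind; compare \cite{Gui73} for the first and \cite{Eym64} for the second.

\begin{lem}\label{weight}
We have $w(KL)\le w(K)w(L)$. For every unitary representation $\pi$ of $H$ and every $f\in C_c(H)$, we have $\|\pi(f)\|\le w(f)\|f\|_{C^*_r(H)}$.
\end{lem}

\begin{proof}
The function $1_{VKV}*1_{VLV}$ is at least $|V|$ on $VKLV$. Integrating gives $|V||VKLV|\le|VKV||VLV|$, and the first assertion follows.

Let $\lambda$ be the left regular representation and $K=\supp f$. For $x\in K$ we have $(\lambda(x)1_V\mid1_{KV})=|V|$. Hence
\[
|V|\,(\pi(f)\xi\mid\eta)=\big((\lambda\otimes\pi)(f)(1_V\otimes\xi)\mid1_{KV}\otimes\eta\big).
\]
By Fell's absorption principle, $\lambda\otimes\pi$ is a multiple of $\lambda$. So $\|\pi(f)\|$ is at most $(|KV|/|V|)^{1/2}\|\lambda(f)\|\le w(f)\|\lambda(f)\|$.
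\end{proof}

To approximate spectral projections while controlling supports, we use the Bernstein polynomials of a step function. For $0<\theta<1$ let
\[
p^\theta_N(x)=\sum_{\theta N<j\le N}\binom Njx^j(1-x)^{N-j}.
\]
This has degree at most $N$ and no constant term. So if $h=f^**f$, then $p_N^\theta(h)\in C_c(H)$ is supported in $L^N$, where $L=(\supp f)^{-1}\supp f$. Note that $w(L^N)\le w(f)^{2N}$.

\begin{lem}\label{bernstein}
\begin{enumerate}
\item[(i)] If $T$ is a positive contraction and $R=1_{(\theta,1]}(T)$, then the $p_N^\theta(T)$ are contractions converging strongly to an operator $P$ with $PR=RP=R$.
\item[(ii)] $|p_N^\theta(x)|\le(1+2x)^N$ for $x\ge0$.
\item[(iii)] Given $\theta$ and $\sigma>0$, there is $t>0$ with $|p_N^\theta|\le\sigma^N$ on $[0,t]$ for all $N$.
\item[(iv)] Given $t,\varepsilon>0$, there is $\theta$ with $|p_N^\theta(x)|\le(x+\varepsilon)^N$ on $[0,t]$ for all $N$.
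\end{enumerate}
\end{lem}

\begin{proof}
For $x\in[0,1]$, the number $p_N^\theta(x)$ is a binomial tail probability. It tends to $0$, $1/2$ or $1$ according as $x<\theta$, $x=\theta$ or $x>\theta$. This gives (i). For $x\ge0$ and $y\ge1$,
\[
|p_N^\theta(x)|\le\sum_{j=0}^Ny^{j-\theta N}\binom Njx^j(1+x)^{N-j}=\big(y^{-\theta}(1+x+xy)\big)^N.
\]
For (ii), take $y=1$. For (iii), take $y^{-\theta}<\sigma$ and then $t$ small. For (iv), take $(1+t)/y<\varepsilon/2$ and then $\theta$ close to $1$.
\end{proof}

The main point is the next lemma. It gives a non-trivial polynomial that vanishes to almost its full degree at all operators of rank at most $d$.

\begin{lem}\label{identity}
Let $d\ge1$ and $0<\delta<1$. There are integers $k,m\ge1$, a constant $C$, and a non-commutative polynomial
\[
Q(X;A)=\sum_{i\in\{1,\dots,k\}^m}c_i\,XA_{i_1}XA_{i_2}\cdots XA_{i_m},\qquad A=(A_1,\dots,A_k),
\]
with the following properties on every Hilbert space $\mathcal H$.
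\begin{enumerate}
\item[(i)] If $T$ has rank at most $d$, $\|T\|\le\Lambda$ and $\|E\|\le\sigma\le\Lambda$, then
\[
\|Q(T+E;A)\|\le C\,(\Lambda^\delta\sigma^{1-\delta})^m\max_j\|A_j\|^m.
\]
\item[(ii)] If $R$ is a projection of infinite rank and $PR=RP=R$, then every strongly dense $*$-subalgebra of $B(\mathcal H)$ contains $A_1,\dots,A_k$ with $Q(P;A)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an integer $\ell\ge2/\delta$. Put $k=2^{\ell+1}d^2$ and $D=d^2(k+k^2+\dots+k^\ell)$. Choose $q$ with $(q+1)^D<2^q$, and put $m=\ell q$.

For any coefficients $c_i$ we have $Q(T+E;A)=\sum_SQ_S$. Here $S$ runs over the subsets of $\{1,\dots,m\}$, and $Q_S$ is obtained by putting $T$ for the occurrences of $X$ numbered by $S$ and $E$ for the others. We impose linear equations on the $c_i$, independent of the operators, which force $Q_S=0$ whenever $|S|>2q$.

Fix such an $S$. Consecutive elements $j<j'$ of $S$ determine a \emph{gap} $\{j,\dots,j'-1\}$. There are at least $2q$ gaps, and their total length is less than $\ell q$. So we can select $q$ gaps of length at most $\ell$. Factor $T=UW$ with $W:\mathcal H\to\mathbb C^d$ and $U:\mathbb C^d\to\mathcal H$. For a word $\alpha=(\alpha_1,\dots,\alpha_l)$ in $\{1,\dots,k\}$ with $1\le l\le\ell$, put
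\[
Y_\alpha=WA_{\alpha_1}EA_{\alpha_2}\cdots EA_{\alpha_l}U\in M_d(\mathbb C).
\]
An index $i$ consists of the words $\alpha^1,\dots,\alpha^q$ in the selected gaps, together with a list $\gamma$ of at most $m-q$ other letters. Its term in $Q_S$ has the form
\[
c_i\,Z_0Y_{\alpha^1}Z_1Y_{\alpha^2}\cdots Y_{\alpha^q}Z_q,
\]
where the operators $Z_j$ depend on $i$ only through $\gamma$. Hence $Q_S=0$ provided that, for every $\gamma$,
\begin{equation}\label{tensor}
\sum_{\alpha^1,\dots,\alpha^q}c_{(\gamma,\alpha^1,\dots,\alpha^q)}\,Y_{\alpha^1}\otimes\dots\otimes Y_{\alpha^q}=0.
\end{equation}
Regard the $D$ entries of the matrices $Y_\alpha$ as commuting indeterminates, and require \eqref{tensor} to hold identically. The left side has $d^{2q}$ entries, each a polynomial of degree $q$ in $D$ variables. So this amounts to at most $d^{2q}(q+1)^D$ homogeneous linear equations in the $c_i$. Over all $S$ and $\gamma$, the number of equations is at most
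\[
2^mk^{m-q}d^{2q}(q+1)^D=k^m\,2^{-q}(q+1)^D<k^m.
\]
There are $k^m$ unknowns, so there is a non-zero solution, which we use to define $Q$. Only the terms $Q_S$ with $|S|\le2q\le\delta m$ remain. This gives (i) with $C=2^m\sum|c_i|$.

For (ii), identify a subspace of $R\mathcal H$ with the Hilbert space having an orthonormal basis $(e_\alpha)$ indexed by the words of length at most $m$. Let $A_je_\alpha=e_{j\alpha}$ when $\alpha$ has length less than $m$, and let $A_j$ vanish on the orthogonal complement of these vectors. Then $Q(P;A)e_\emptyset=\sum c_ie_i\ne0$. Multiplication is strongly continuous on bounded sets, so Kaplansky's density theorem gives (ii).
\end{proof}

We divide the proof of Theorem \ref{groupthm} into four steps. The first two prove the GCR statement, and the last two are needed only for the CCR statement.

\begin{proof}[Proof of Theorem \ref{groupthm}]
Suppose that $C^*_r(H)$ is GCR, and let $\pi$ be an irreducible unitary representation of $H$.

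\emph{A minimal quotient dominating $\pi$.}
By Lemma \ref{weight} and Zorn's lemma, there is an ideal $I$ of $C^*_r(H)$ that is maximal subject to the condition that $B=C^*_r(H)/I$ satisfies
\begin{equation}\label{dominate}
\|\pi(f)\|\le w(f)\|f\|_B\qquad\text{for all }f\in C_c(H).
\end{equation}
The algebra $B$ is non-zero and GCR. Let $J\subset B$ be as in Lemma \ref{gcr}. By maximality there is $f_0\in C_c(H)$ with $w(f_0)\|f_0+J\|<\|\pi(f_0)\|=1$. Put
\[
h_0=f_0^**f_0,\qquad\omega_0=w(f_0)^2,\qquad\Lambda_0=1+2\|h_0\|_B.
\]
Choose $\|h_0+J\|<t_0<\sigma_0<1/\omega_0$. By Lemma \ref{bernstein}(iv), there is $\theta_0$ with $|p_N^{\theta_0}|\le\sigma_0^N$ on $[0,t_0]$. The functions $x_N=p_N^{\theta_0}(h_0)$ satisfy
\begin{equation}\label{xN}
\|x_N\|_B\le\Lambda_0^N,\qquad\|x_N+J\|\le\sigma_0^N,\qquad w(x_N)\le\omega_0^N.
\end{equation}
The projection $R_0=1_{(\theta_0,1]}(\pi(h_0))$ is non-zero, since $\|\pi(h_0)\|=1$. The operators $\pi(x_N)$ converge strongly to some $P_0$ with $P_0R_0=R_0P_0=R_0$.

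\emph{An operator of finite rank.}
By Lemma \ref{gcr}, there is $d\ge1$ with $\rk_{t_0}\rho(h_0)\le d$ for all $\rho\in\widehat B$. Splitting the spectrum of $\rho(h_0)$ at $t_0$ gives $\rho(x_N)=T+E$, where $T$ has rank at most $d$, $\|T\|\le\Lambda_0^N$ and $\|E\|\le\sigma_0^N$. Since $\omega_0\sigma_0<1$, we can choose $\delta$ with $\omega_0\Lambda_0^\delta\sigma_0^{1-\delta}<1$. Take $Q$ from Lemma \ref{identity} for $d$ and $\delta$.

Let $a=(a_1,\dots,a_k)$ be any tuple in $C_c(H)$, with supports in a compact set $K$. Then $Q(x_N;a)$ is supported in $((\supp x_N)K)^m$, so $w(Q(x_N;a))\le\omega_0^{mN}w(K)^m$. Apply Lemma \ref{identity}(i) in each $\rho\in\widehat B$, and then \eqref{dominate}. With $C'$ independent of $N$, we obtain
\[
\|Q(\pi(x_N);\pi(a))\|\le C'\big(\omega_0\Lambda_0^\delta\sigma_0^{1-\delta}\big)^{mN}\longrightarrow0.
\]
So $Q(P_0;\pi(a))=0$ for every $a$. By Lemma \ref{identity}(ii), $R_0$ has finite rank. Thus $(\pi(h_0)-\theta_0)_+$ is a non-zero operator of finite rank in $\pi(C^*(H))$. As $\pi$ is irreducible, its image contains all compact operators. Hence $C^*(H)$ is GCR.

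\emph{A product inequality.}
We claim that if $g_1,\dots,g_j\in C_c(H)$ satisfy $\|\pi(g_i)\|=1$, with repetitions allowed, then
\begin{equation}\label{product}
\sup_{\rho\in\widehat B}\prod_{i=1}^jw(g_i)\|\rho(g_i)\|\ge1.
\end{equation}
Let $\varepsilon>0$, and choose $\theta$ by Lemma \ref{bernstein}(iv) for $t=\max_i\|g_i\|_B^2$. The strong limits $P_i$ of $\pi(p_N^\theta(g_i^**g_i))$ are non-zero. By irreducibility there are $b_i\in C_c(H)$ with $P_1\pi(b_1)P_2\cdots\pi(b_{j-1})P_j\ne0$. So the norm in $\pi$ of
\[
p_N^\theta(g_1^**g_1)*b_1*\dots*b_{j-1}*p_N^\theta(g_j^**g_j)
\]
has positive lower limit as $N\to\infty$. By \eqref{dominate}, this norm is at most a constant times
\[
\Big(\sup_\rho\prod_iw(g_i)^2\big(\|\rho(g_i)\|^2+\varepsilon\big)\Big)^N.
\]
The supremum is therefore at least $1$. Letting $\varepsilon\to0$ proves \eqref{product}.

\emph{The CCR case.}
Now suppose that $C^*_r(H)$ is CCR, but that $\pi(f)$ is not compact for some $f\in C_c(H)$. We may assume $\|\pi(f)\|=1$. Put $h=f^**f$, $\omega=w(f)^2$ and $\Lambda=1+2\|h\|_B$. Choose $\theta\in(0,1)$ with $\rk_\theta\pi(h)=\infty$. Let $y_N=p_N^\theta(h)$, and let $P$ be the strong limit of $\pi(y_N)$. Choose an integer $\kappa\ge1$, and then $\sigma\in(0,1)$, such that
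\begin{equation}\label{half}
\omega\Lambda(\omega_0\sigma_0)^\kappa<\tfrac12,\qquad\omega(\Lambda\sigma)^{1/2}(\omega_0\Lambda_0)^\kappa<\tfrac12.
\end{equation}
By Lemma \ref{bernstein}(iii), there is $t>0$ with $|p_N^\theta|\le\sigma^N$ on $[0,t]$.

Let $d\ge1$ be arbitrary, and take $Q$ from Lemma \ref{identity} for $d$ and $\delta=1/2$. By Lemma \ref{identity}(ii) and irreducibility, there are $a_1,\dots,a_k,b\in C_c(H)$ with $Q(P;\pi(a))\pi(b)P_0\ne0$. Put $n=mN$ and
\[
g=Q(y_N;a)*b*x_{\kappa n}.
\]
Then $\liminf_N\|\pi(g)\|>0$. By \eqref{xN} and Lemma \ref{identity}(i), there is $C'$, independent of $N$ and of $\rho\in\widehat B$, such that $w(g)\le C'(\omega\omega_0^\kappa)^n$ and
\[
\|\rho(g)\|\le C'\begin{cases}
(\Lambda\Lambda_0^\kappa)^n&\text{always},\\
(\Lambda\sigma_0^\kappa)^n&\text{if }\rho(J)=0,\\
((\Lambda\sigma)^{1/2}\Lambda_0^\kappa)^n&\text{if }\rk_t\rho(h)\le d.
\end{cases}
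\]
Fix a large $N$. Put $n_d=n$ and $g_d=g/\|\pi(g)\|$, and let $z_d=(w(g_d)^2g_d^*g_d)^{1/(2n_d)}$, computed in $B$. By \eqref{half}, if $N$ is large enough, then
\[
\|z_d\|\le2\omega\Lambda(\omega_0\Lambda_0)^\kappa,\qquad\|z_d+J\|\le\tfrac12,\qquad\|\rho(z_d)\|\le\tfrac12\ \text{ if }\rk_t\rho(h)\le d.
\]
In particular $(z_d-\frac12)_+\in J$. Since $\widehat J$ is Hausdorff, the function $\varphi_d(\rho)=\|\rho((z_d-\frac12)_+)\|$ belongs to $C_0(\widehat J)$ \cite[3.3.7 and 3.3.9]{Dix77}.

The sequence $(\varphi_d)$ is uniformly bounded. It tends to zero pointwise, because each $\rho(h)$ is compact. Hence it tends to zero weakly. By Mazur's theorem, some finite convex combination with rational coefficients satisfies $\sum c_d\varphi_d\le1/4$. For every $\rho\in\widehat B$, the inequality of arithmetic and geometric means now gives
\[
\prod_d\big(w(g_d)\|\rho(g_d)\|\big)^{c_d/n_d}=\prod_d\|\rho(z_d)\|^{c_d}\le\sum_dc_d\|\rho(z_d)\|\le\tfrac34.
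\]
After clearing denominators in the exponents, this contradicts \eqref{product}. So $C^*(H)$ is CCR.
\end{proof}

\begin{rmk}
Fell's absorption principle, and with it Lemma \ref{weight}, holds for covariant representations of any $C^*$-dynamical system $(A,H,\alpha)$. The proof above therefore applies with $C_c(H,A)$ in place of $C_c(H)$. It shows that $A\rtimes_\alpha H$ is GCR (respectively CCR) if and only if $A\rtimes_{\alpha,r}H$ is.
\end{rmk}

\section{REPRESENTATIONS INDUCED FROM STABILIZERS}\label{induced}

For second countable Hausdorff groupoids the results of this section are known \cite{MRW87,Cla07,IW09}. We use the bimodule of \cite{MRW87}. The usual proofs depend on Renault's disintegration theorem, so we give direct ones that need no countability.

Fix $u\in\gus$, put $O=[u]$ and $F=\overline O$, and assume that $r:G_u\to F$ is open. Write $X=G_u$ and $H=\gudu$, and let $\beta$ be a left Haar measure on $H$. In this section $H$ is viewed as a groupoid, so $a^*(h)=\overline{a(h^{-1})}$ for $a\in C_c(H)$. Multiplication by $\Delta_H^{-1/2}$ identifies the resulting full and reduced $C^*$-algebras with the usual ones.

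The right action of $H$ on $X$ is free and proper, and it preserves $\lambda_u$. The map $(x,y)\mapsto xy^{-1}$ from $X\times X$ onto $G|_O$ is continuous, and its fibres are the diagonal $H$-orbits. It is also open. Indeed, if $\gamma_i\to xy^{-1}$, then along a subnet $s(\gamma_i)=r(y_i)$ with $y_i\to y$, and $(\gamma_iy_i,y_i)\to(x,y)$. So $G|_O\cong(X\times X)/H$ is locally compact Hausdorff.

For $\xi,\eta\in C_c(X)$, $a\in C_c(H)$, and $f$ in $\CC(G)$ or $C_c(G|_O)$, define $f\xi$ by the formula \eqref{kernel}, and put
\begin{gather*}
\xi a(x)=\int\xi(xh)a(h^{-1})\,d\beta(h),\qquad
\langle\xi,\eta\rangle(h)=\int\overline{\xi(x)}\eta(xh)\,d\lambda_u(x),\\
[\xi,\eta](xy^{-1})=\int\xi(xh)\overline{\eta(yh)}\,d\beta(h).
\end{gather*}

\begin{lem}\label{morita}
With these operations, $C_c(X)$ completes to a $C^*(G|_O)$--$C^*(H)$ imprimitivity bimodule $\mathcal X$. The left action of $\CC(G)$ extends to an action of $C^*(G)$ on $\mathcal X$ by adjointable operators.
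\end{lem}

\begin{proof}
The algebraic identities, such as $[\xi,\eta]\zeta=\xi\langle\eta,\zeta\rangle$, follow from Fubini's theorem and the invariance of the measures. We check positivity, fullness and boundedness.

Put $\xi_x(h)=\xi(xh)$. By properness there is a non-negative $c\in C_c(X)$ with $\int c(xh)\,d\beta(h)=1$ for $x\in\supp\xi$. Then
\[
\langle\xi,\xi\rangle=\int c(x)\,\xi_x^**\xi_x\,d\lambda_u(x)\ge0\quad\text{in }C^*(H).
\]
Choose non-negative $\eta_i\in C_c(X)$ with supports shrinking to $u$, scaled so that $e_i=\langle\eta_i,\eta_i\rangle$ has integral $1$. The $e_i$ are non-negative and symmetric, and their supports shrink to the identity. So $\xi e_i\to\xi$ and $e_i*a\to a$ uniformly, with supports in fixed compact sets. It follows that $[\xi,\xi]$ is the $I$-norm limit of $[\xi e_i,\xi]=[\xi,\eta_i]*[\xi,\eta_i]^*$, and so is positive. It also follows that $\langle\eta_i,\eta_ia\rangle\to a$, so the right inner product is full. The left one is full by the Stone--Weierstrass theorem, since averaging over $H$ maps $C_c(X\times X)$ onto $C_c(G|_O)$.

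Let $C_\xi=\|\xi\|_{L^1(\lambda_u)}\sup_x\|\xi_x\|_{L^1(\beta)}$, which is finite. Fubini's theorem, applied also to the adjoints, gives
\[
\|\langle\xi,f\xi\rangle\|_I\le C_\xi\|f\|_I,\qquad\|[\xi a,\xi]\|_I\le C_\xi\|a\|_I.
\]
Let $\phi$ be a state of $C^*(H)$ and $g=f^**f$. Repeated use of the Cauchy--Schwarz inequality gives
\[
\phi(\langle\xi,g\xi\rangle)\le\phi(\langle\xi,\xi\rangle)^{1-2^{-n}}\phi(\langle\xi,g^{2^n}\xi\rangle)^{2^{-n}}\le\phi(\langle\xi,\xi\rangle)^{1-2^{-n}}C_\xi^{2^{-n}}\|f\|_I^2.
\]
Letting $n\to\infty$, we see that the left action is $I$-norm decreasing on the Hilbert space defined by $\phi(\langle\cdot,\cdot\rangle)$. It is therefore bounded by the full $C^*$-norm. As $\phi$ is arbitrary, $\langle f\xi,f\xi\rangle\le\|f\|^2\langle\xi,\xi\rangle$. This applies to both $\CC(G)$ and $C_c(G|_O)$. The same argument with states of $C^*(G|_O)$ gives $[\xi a,\xi a]\le\|a\|^2[\xi,\xi]$.
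\end{proof}

For a representation $\tau$ of $C^*(H)$, let $\Ind_u\tau$ be the representation of $C^*(G)$ on $\mathcal X\otimes_{C^*(H)}\mathcal H_\tau$. The set $W=O\cup(\gus\setminus F)$ is open and invariant, so the closure $J_u$ of $\CC(G|_W)$ is an ideal of $C^*(G)$. Restriction maps $\CC(G|_W)$ onto $C_c(G|_O)$, and $f\in\CC(G|_W)$ acts on $\mathcal X$ through its restriction. So $J_u$ and $C^*(G|_O)$ have the same image in the operators on $\mathcal X$.

\begin{prop}\label{indprop}
Let $\tau$ be an irreducible representation of $C^*(H)$. Then $\Ind_u\tau$ is irreducible, and the following hold.
\begin{enumerate}
\item[(i)] The image of $\Ind_u\tau$ contains the compact operators if and only if the image of $\tau$ does.
\item[(ii)] If the image of $\Ind_u\tau$ consists of compact operators, then so does the image of $\tau$. The converse holds if $[u]$ is closed.
\item[(iii)] If $\tau$ factors through $C^*_r(H)$, then $\Ind_u\tau$ factors through $C^*_r(G)$.
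\end{enumerate}
\end{prop}

\begin{proof}
By the Rieffel correspondence \cite[\S3.3]{RW98}, $\Ind_u\tau$ is irreducible on $J_u$, and $(\Ind_u\tau)(J_u)$ is Morita equivalent to $\tau(C^*(H))$. An irreducible $C^*$-algebra of operators contains the compact operators exactly when it has an ideal Morita equivalent to $\mathbb C$, and then each of its non-zero ideals contains them. It equals the compact operators exactly when it is itself Morita equivalent to $\mathbb C$. This proves (i) and (ii), because $J_u=C^*(G)$ when $[u]$ is closed.

The map $\xi\otimes a\mapsto\xi a$ is an isometric intertwiner from the representation induced by the regular representation of $H$ into $L^u$. Induction preserves weak containment, so (iii) follows.
\end{proof}

\begin{prop}\label{exhaust}
If $G$ is regular, then every irreducible representation $\pi$ of $C^*(G)$ is equivalent to $\Ind_u\tau$ for some $u\in\gus$ and some irreducible representation $\tau$ of $C^*(\gudu)$.
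\end{prop}

\begin{proof}
By partitions of unity, there is a largest open invariant set $U$ with $M(C_c(U))=0$. Its complement $F$ is non-empty. Suppose that $W_1,W_2$ are open invariant sets that meet $F$. Then $\pi$ is non-zero on both ideals $\CC(G|_{W_i})$, and so, by irreducibility, on their product. Each $f_i\in\CC(G|_{W_i})$ satisfies $f_i=b_if_i=f_ib_i$ for some $b_i\in C_c(W_i)$, so $\pi(f_1*f_2)=\pi(f_1)M(b_1b_2)\pi(f_2)$. Hence $W_1\cap W_2$ meets $F$. Thus $F$ is irreducible.

By regularity there is $u\in F$ for which $r:G_u\to F$ is open, and then $F=\overline{[u]}$. We use the notation above. Let $f\in\CC(G|_W)$, and let $c$ be greater than the $I$-norm of its restriction to $G|_O$. By Lemma \ref{semicont}, the set
\[
\Big\{v\in\gus:\int|f|\,d\lambda^v\ge c\ \text{ or }\int|f|\,d\lambda_v\ge c\Big\}
\]
is compact. It is contained in $U$. Choose $b\in C_c(U)$ with values in $[0,1]$ and equal to $1$ on this set. Since $M(b)=0$,
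\[
\|\pi(f)\|=\|\pi((1-b)f(1-b))\|\le\|(1-b)f(1-b)\|_I\le c.
\]
So $\pi|_{J_u}$ comes from an irreducible representation of $C^*(G|_O)$. By Lemma \ref{morita}, it is equivalent to $(\Ind_u\tau)|_{J_u}$ for some irreducible $\tau$. An irreducible representation is determined by its restriction to an ideal on which it is non-zero. Hence $\pi$ is equivalent to $\Ind_u\tau$.
\end{proof}

\section{CHARACTERIZING GCR AND CCR GROUPOID $C^*$-ALGEBRAS}

\begin{thm}\label{mainthm}
Let $G$ be a locally compact groupoid with Hausdorff unit space and a Haar system. The following are equivalent:
\begin{enumerate}
\item[(a)] $C^*_r(G)$ is GCR;
\item[(b)] $C^*(G)$ is GCR;
\item[(c)] $G$ is regular and $C^*(\gudu)$ is GCR for every $u\in\gus$;
\item[(d)] $G$ is regular and $C^*_r(\gudu)$ is GCR for every $u\in\gus$.
\end{enumerate}
The same holds with CCR in place of GCR, provided that in \textup{(c)} and \textup{(d)} the orbits are also required to be closed.
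\end{thm}

\begin{proof}
We treat the two cases together. Assume (a). Theorem \ref{orbitthm} gives the conditions on the orbits. In particular, Proposition \ref{indprop} applies at every unit $u$. If $\tau$ is an irreducible representation of $C^*_r(\gudu)$, then $\Ind_u\tau$ is an irreducible representation of $C^*_r(G)$. So parts (i) and (ii) of that proposition give (d).

Theorem \ref{groupthm} shows that (d) implies (c). Propositions \ref{exhaust} and \ref{indprop} show that (c) implies (b). Finally, (b) implies (a) because both properties pass to quotients.
\end{proof}

In the second countable case the criterion takes its familiar form.

\begin{thm}\label{countable}
Let $G$ be as in Theorem \ref{mainthm} and second countable. Then $C^*_r(G)$ is GCR if and only if $\gus/G$ is $T_0$ and all stabilizers are GCR. It is CCR if and only if $\gus/G$ is $T_1$ and all stabilizers are CCR.
\end{thm}

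\begin{proof}
By Theorem \ref{mainthm}, it is enough to show that $G$ is regular when $\gus/G$ is $T_0$. This is a standard Baire category argument; compare \cite{Ram90}. Let $F$ be irreducible. The saturations of the non-empty members of a countable base for $F$ are open and dense in $F$. So the points with dense orbit form a comeagre subset of $F$. By the $T_0$ property, they form a single orbit $[u]$. Since $G_u$ is $\sigma$-compact, Baire's theorem gives a compact $K\subset G_u$ such that $r(K)$ has non-empty interior in $F$. Now apply Lemma \ref{open}.
\end{proof}

\begin{rmk}
Without second countability, regularity cannot be replaced by a condition on the orbit space alone. Let $\mathbb R$ with the discrete topology act by translation on the real line. The transformation groupoid has one orbit and trivial stabilizers. It is not regular, so its $C^*$-algebra is not GCR.
\end{rmk}

\end{document}
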